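\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[centering,text={15.5cm,22cm}]{geometry}
\usepackage[linktocpage]{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Mult}{Mult}
\DeclareMathOperator{\ev}{ev}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Ut}{\widetilde{\mathcal{U}}}
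\newcommand{\A}{\mathbf{A}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Tropical virtual classes and rational curves on complete intersections]{Tropical virtual classes, Chebyshev constants, and rational curves on complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a genus zero tropical correspondence theorem for complete intersections. We write down piecewise linear functions on the moduli space of rational tropical curves whose product is a cycle of the expected dimension, supported on the curves contained in a given tropical complete intersection. No tropical smoothness or genericity is needed. This cycle computes Gromov-Witten invariants of complete intersections in products of projective spaces, including those of the quintic threefold in every degree, and log Gromov-Witten invariants of nef complete intersections in toric varieties. The multiplicities are local, they count the lifts of isolated tropical curves, and in the transverse case they are lattice indices.
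\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Rational curves in a toric variety can be counted tropically \cite{Mi,NS,Ran,AGr,MRud}. Each tropical curve is weighted by a lattice index, and Mandel and Ruddat \cite{MR} showed how to compute this index locally by brackets of polyvector fields. Much of the interest in such counts comes from mirror symmetry, where the varieties of first importance are compact Calabi-Yau manifolds such as the quintic threefold. For these, one would like to count the tropical curves which lie in a tropical hypersurface.

There are two obstacles. The tropical curves move in families which are too large: a smooth tropical cubic surface can contain infinitely many lines \cite{Vig}. Moreover, the algebraic count is itself virtual, being the degree of an Euler class. Gathmann and Ochse \cite{GO} posed the problem of constructing tropical virtual classes, and pointed out that the Chern class construction had no tropical counterpart. We provide one, for rational curves of any degree in any tropical complete intersection $\cY$. Our results are:
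\begin{enumerate}
\item an explicit tropical cycle of the expected dimension, supported on the curves contained in $\cY$, see Definition \ref{VirDfn} and Theorem \ref{MainThm}(1);
\item a correspondence theorem. The cycle computes the genus zero Gromov-Witten invariants of the algebraic complete intersection, see Corollary \ref{GWCor}. It does so separately for each connected component of the space of tropical curves in $\cY$, and for every algebraic lift of $\cY$, see Theorem \ref{MainThm}(2),(3);
\item a local formula for the cycle, with one group of factors for each point at which the defining equations bend along the curve, see Theorem \ref{LocalThm}. In the transverse case this gives the multiplicities studied in \cite{MR}, see Corollary \ref{SimpleCor}.
\end{enumerate}

\subsection{Rational curves on the quintic threefold}
The formula is short enough to state in full in the main example.

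\begin{eg}\label{QuinticEx}
Let $F$ be any tropical polynomial on $\RR^4$ with rational coefficients and with the Newton polytope of a general quintic. Let $\cY$ be its corner locus. A rational tropical curve $h\colon\Gamma\to\RR^4$ of degree $d$ has $5d$ labelled legs, $d$ in each of the directions $-e_1,\ldots,-e_4$ and $e_1+\cdots+e_4$. These curves form a fan $\fT$ of dimension $5d+1$.

Choose one leg as the root. Let the height function on $\Gamma$ increase with unit speed towards the root and vanish where the paths from two other fixed legs to the root meet. For any other leg $i$ and $x\in\Gamma$, let $d_i(x)$ be the height at which the paths from $x$ and from $i$ to the root meet. Let $\Phi$ be the sum of $F\circ h$ and of the functions $d_i$ for the non-root legs of direction $e_1+\cdots+e_4$. For $0\le j\le 5d$ put
\[
\rho_j(h)=\max_{i_1,\ldots,i_j}\ \min_{x\in\Gamma}\ \big(\Phi(x)-d_{i_1}(x)-\cdots-d_{i_j}(x)\big).
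\]
These are $5d+1$ piecewise linear functions on $\fT$. Taking their corner loci one after another leaves finitely many curves $h$, with rational weights $\Mult(h)$. We prove that all these curves lie in $\cY$ and that
\[
\frac{1}{(d!)^5}\sum_{h}\Mult(h)=N_d,
\]
where $N_1=2875$, $N_2=4876875/8,\ldots$ are the genus zero Gromov-Witten invariants of the quintic.
\end{eg}

When $F$ comes from a toric degeneration, Yamamoto \cite[Thm.~1.2]{Yam} contracts $\cY$ onto the affine manifold with singularities of the Gross-Siebert program. The curves counted above then give maps from trees to that manifold.

\subsection{Lifting tropical curves}
In the same way, every tropical cubic surface contains $27$ lines counted with our multiplicities. The theorem also says where the algebraic curves are. Suppose the expected dimension is zero and $h$ is an isolated tropical curve in $\cY$. Then \emph{every} algebraic lift of $\cY$ contains exactly $\Mult(h)$ labelled curves which tropicalize to $h$, counted with multiplicity. The same holds for the sum of the multiplicities over any bounded connected component of the space of curves in $\cY$. For isolated curves, realizability inside the complete intersection is therefore decided by a finite polyhedral computation.

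\subsection{Relationship with earlier work}
Gathmann and Ochse \cite{GO} reduce the construction of moduli cycles for smooth tropical hypersurfaces to finding local weights which satisfy certain compatibilities. They find such weights for lines in surfaces, and verify the number $27$ for one cubic. Target curves are treated in \cite{GMO}. Mak and Ruddat \cite{MakR} found by computer, for one degeneration of the quintic, tropical lines in the affine base whose multiplicities add up to $2875$. The decomposition formula of \cite{ACGS} applies very generally, but the weight it gives to a tropical curve is again a log Gromov-Witten invariant. Ranganathan and Usatine \cite{RU} use Euler classes on spaces of log maps to toric varieties to show that the genus zero theory of a wonderful model depends only on the matroid. We know of no earlier combinatorial correspondence theorem for the quintic in all degrees.

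Our proof combines several known ideas. The description of the invariants by an Euler class is due to Kontsevich \cite{Kon}, and filtering the bundle by order of vanishing at a marked point is the method of Gathmann \cite{Gat}. Describing bundles by piecewise linear families of norms comes from the theory of toric vector bundles \cite{Pay,KM}. The polynomials of least norm in Lemma \ref{Cheb} are a weighted form of Bhargava's $P$-orderings \cite{Bh}. The statement by connected components is modelled on Osserman and Rabinoff \cite{OR}. The new point is that the resulting Chebyshev constants are tropical Chern roots, and that their product is supported on the curves in $\cY$.

Our results concern genus zero and insertions from the ambient variety. We have not compared our weights curve by curve with those of \cite{GO} or \cite{MakR}.

\section{Review of tropical curves and Euler classes}

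\begin{ntn}
Let $N$ be a lattice of rank $r$ with dual $M$, and let $T$ be the torus with characters $z^m$, $m\in M$. Let $K$ be the field of complex Puiseux series in $t$, with $\log|q|=-\val(q)$. Tropicalization means $\log|\cdot|$. Accordingly, the toric divisor $D_u$ of a ray with primitive generator $u$ satisfies $\ord_{D_u}z^m=-\langle m,u\rangle$.

A \textbf{tropical polynomial} is an expression $F=\max_{m\in P}(c_m+\langle m,\cdot\rangle)$ with $P\subset M$ finite and nonempty and $c_m\in\QQ$. We put $\varphi=\max_{m\in P}\langle m,\cdot\rangle$. A monomial $m$ is \textbf{active} at a point if it attains the maximum there, and $V(F)\subset N_\RR$ is the set where at least two monomials are active. A \textbf{lift} of $F$ is a Laurent polynomial $Q=\sum_{m\in P}q_mz^m$ over $K$ with $\log|q_m|=c_m$.
\end{ntn}

\subsection{Tropical curves}\label{TropSection}
A \textbf{degree} is a map $\Delta\colon I\to N$ with $\sum_i\Delta(i)=0$, where $I$ is finite and $\#I\ge3$. Put $I^\circ=\Delta^{-1}(0)$. A rational tropical curve of degree $\Delta$ is a metric tree $\Gamma$ with unbounded legs $E_i$, $i\in I$, together with a balanced map $h\colon\Gamma\to N_\RR$ which is affine on edges and has outgoing slope $\Delta(i)$ on $E_i$. These curves form a balanced fan $\fT_\Delta$ of dimension $\#I+r-3$ with all weights equal to one \cite{GKM}.

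We use the following coordinates. Choose three elements $\infty,0,1\in I$ and put $J=I\setminus\{\infty\}$. The \textbf{height} on $\Gamma$ increases with unit speed towards the root $E_\infty$, and it vanishes where the paths from $E_0$ and $E_1$ to the root meet. For $i,j\in J$ let $d_{ij}$ be the height where the paths from $E_i$ and $E_j$ meet, and put $d_{ii}=-\infty$. Then $\Gamma$ is the quotient of $J\times\RR$ which identifies $(i,s)$ with $(j,s)$ for $s\ge d_{ij}$. We set
\begin{align}\label{coords}
d_j(i,s)=\max(s,d_{ij}),\qquad\text{so that}\qquad h(x)=\eta-\sum_{j\in J}d_j(x)\Delta(j)
\end{align}
for a unique $\eta\in N_\RR$. The $d_{ij}$ and $\eta$ embed $\fT_\Delta$ in a vector space.

We use tropical cycles with rational weights. A continuous rational piecewise linear function $\rho$ on a cycle $Z$ with weights $\omega$ has a \textbf{divisor} $\rho\cdot Z$ \cite{AR}. Its weight on a cell $\tau$ of codimension one is
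\[
\sum_{\sigma\supset\tau}\omega(\sigma)\,d\rho_\sigma(u_{\sigma/\tau})-d\rho_\tau\Big(\sum_{\sigma\supset\tau}\omega(\sigma)u_{\sigma/\tau}\Big),
\]
where the $u_{\sigma/\tau}$ are primitive normal vectors. These operations are local, they commute, and affine functions act by zero.

\subsection{Algebraic curves}\label{AlgSection}
Let $U$ be the variety of pairs consisting of a point $y\in T$ and distinct points $(a_i)_{i\in J}$ of the affine $w$-line with $a_0=0$ and $a_1=1$. Put $a_\infty=\infty$. Such a pair defines a rational map $f\colon\PP^1\dashrightarrow T$ by
\[
f^*z^m=z^m(y)\prod_{i\in J}(w-a_i)^{-\langle m,\Delta(i)\rangle}.
\]
The nonconstant differences $a_i-a_j$ and the point $y$ embed $U$ as a closed subvariety of a torus $\TT$. Its tropicalization is $\fT_\Delta$, with $d_{ij}=\log|a_i-a_j|$ and $\eta=\log|y|$, cf.\ \cite{GM}.

For a tropical polynomial $F$ and $m\in P$, put
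\begin{align}\label{gm}
k=\sum_{i\in I}\varphi(\Delta(i)),\qquad e_{im}=\varphi(\Delta(i))-\langle m,\Delta(i)\rangle\ge0,\qquad g_m=z^m(y)\prod_{i\in J}(w-a_i)^{e_{im}}.
\end{align}
The polynomial $g_m$ has degree $k-e_{\infty m}$. For each $i\in I$ some $e_{im}$ vanishes, so the $g_m$ generate $\cO_{\PP^1}(k)$.

Now fix tropical polynomials $F_1,\ldots,F_c$ and put $\cY=\bigcap_aV(F_a)$. Fix also \textbf{incidence conditions} $\A$, by which we mean finitely many pairs $(i_b,H_b)$ with $i_b\in I^\circ$ and $H_b$ a tropical polynomial. We are interested in the closed rational polyhedral set
\[
\fT_\Delta(\cY,\A)=\{h\in\fT_\Delta : h(\Gamma)\subset\cY\text{ and }h(E_{i_b})\in V(H_b)\text{ for all }b\}.
\]

Let $X$ be a smooth projective toric variety whose fan refines the normal fans of all the Newton polytopes. Each of our tropical polynomials $F$ determines a nef line bundle $L_F$ on $X$, generated by the $z^m$ with $m\in P$. For $f\in U$ we identify $f^*L_F$ with $\cO(k)$ by $z^m\mapsto g_m$. We work in either of two settings.
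\begin{itemize}
\item \textbf{Absolute.} Here $X$ is a product of projective spaces, and every nonzero $\Delta(i)$ is the primitive generator of a ray of its fan. The stack $\Mbar$ parametrizes genus zero stable maps to $X$ with markings $I^\circ$, in the class determined by $\Delta$. The group $\fS$ consists of the permutations of $I\setminus I^\circ$ which preserve $\Delta$.
\item \textbf{Logarithmic.} Here $X$ and $\Delta$ are arbitrary. The stack $\Mbar$ parametrizes genus zero stable log maps to $X$, with its toric boundary, with contact orders $\Delta$. The group $\fS$ is trivial.
\end{itemize}
In both settings $\Mbar$ is a normal, irreducible, proper Deligne-Mumford stack which contains $[U/\fS]$ as a dense open substack. See \cite{FP,KP} for the first and \cite{Ran} for the second.

Let $V_a$ be the vector bundle on $\Mbar$ with fibres $H^0(C,f^*L_{F_a})$. Its rank is $k_a+1$, where $k_a$ is the number $k$ of \eqref{gm} for $F_a$. Put
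\[
E=\bigoplus_aV_a\oplus\bigoplus_b\ev_{i_b}^*L_{H_b}.
\]
Lifts of the $F_a$ and $H_b$ define a section of $E$ over $K$. We write $Z$ for its zero locus and $[Z]^{\vir}$ for its localized top Chern class \cite[\S14.1]{Ful}.

Let $Y\subset X_K$ be cut out by the lifts of the $F_a$. Suppose that $Y$ is smooth of codimension $c$, and in the logarithmic setting that it is transverse to the toric strata. By Bertini's theorem this holds for general lifts. Then the virtual class of the space $\Mbar(Y)$ of maps to $Y$ is the localized top Chern class of $\bigoplus V_a$. In the absolute setting this is \cite{KKP}. In the logarithmic setting $Y\to X$ is strict, and the same argument applies to the sequence of log tangent bundles, using the functoriality of \cite{Man}. So when $[Z]^{\vir}$ has dimension zero,
\begin{align}\label{Lefschetz}
\deg[Z]^{\vir}=\int_{[\Mbar(Y)]^{\vir}}\prod_b\ev_{i_b}^*c_1(L_{H_b}).
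\end{align}
Here $\Mbar(Y)$ includes all curve classes on $Y$ with the given image in $X$.

\section{Tropical virtual classes}

\subsection{The definition}
Let $F$ be a tropical polynomial and $h\in\fT_\Delta$. We define a function on $\Gamma$ by
\begin{align}\label{Phi}
\Phi=F\circ h+\sum_{i\in J}\varphi(\Delta(i))\,d_i=\max_{m\in P}\Big(c_m+\langle m,\eta\rangle+\sum_{i\in J}e_{im}d_i\Big).
\end{align}
It is constant far out on each leg $E_i$ with $i\in J$, and it has slope $k$ far out on $E_\infty$. For $0\le j\le k$, the $j$-th \textbf{tropical Chern root} of $F$ is
\begin{align}\label{rho}
\rho_j(h)=\max_{i_1,\ldots,i_j\in J}\ \min_{x\in\Gamma}\ \big(\Phi(x)-d_{i_1}(x)-\cdots-d_{i_j}(x)\big).
\end{align}
Repetitions among the $i_n$ are allowed. The minimum exists by the behaviour of $\Phi$ on the legs. By \eqref{coords}, the expression in parentheses is a rational piecewise linear function of $(h,s)$ for $x=(i,s)$, and it is Lipschitz in $h$ uniformly in $x$. Hence $\rho_j$ is continuous and rational piecewise linear.

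\begin{dfn}\label{VirDfn}
Let $\rho_{a,0},\ldots,\rho_{a,k_a}$ be the tropical Chern roots of $F_a$. The \textbf{tropical virtual class} is the cycle
\begin{align}\label{vir}
[\fT_\Delta(\cY,\A)]^{\vir}=\prod_a\prod_{j=0}^{k_a}\rho_{a,j}\cdot\prod_bH_b(h(E_{i_b}))\cdot\fT_\Delta.
\end{align}
If it has dimension zero, we write $\Mult(h)$ for its weight at $h$.
\end{dfn}

This cycle has the same dimension as $[Z]^{\vir}$. Note that the definition does not require $h(\Gamma)$ to lie in $\cY$.

\subsection{The Main Theorem}

\begin{thm}\label{MainThm}
\begin{enumerate}
\item The tropical virtual class is supported on $\fT_\Delta(\cY,\A)$. It does not depend on the choice of $\infty,0,1\in I$, and in particular it is $\fS$-invariant.
\end{enumerate}
Suppose now that it has dimension zero, and choose arbitrary lifts of the $F_a$ and $H_b$.
\begin{enumerate}
\setcounter{enumi}{1}
\item The stack $Z$ is a disjoint union of open and closed substacks $Z_{\fS\cC}$, possibly empty, indexed by the $\fS$-orbits of connected components $\cC$ of $\fT_\Delta(\cY,\A)$. A curve in $U(K)$ which lies in $Z$ and tropicalizes into $\cC$ belongs to $Z_{\fS\cC}$, and
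\[
\deg[Z_{\fS\cC}]^{\vir}=\frac1{|\fS|}\sum_{h\in\fS\cC}\Mult(h).
\]
\item If $\cC$ is bounded, then only finitely many curves in $U(K)$ lie in $Z$ and tropicalize into $\cC$. Their number, counted with the lengths of the zero scheme, is $\sum_{h\in\cC}\Mult(h)$.
\end{enumerate}
\end{thm}

The proof occupies \S\ref{ProofSection}. Summing (2) over all orbits and using \eqref{Lefschetz} gives the correspondence theorem.

\begin{cor}\label{GWCor}
In either setting, for $Y$ as in \S\ref{AlgSection} and in expected dimension zero,
\[
\int_{[\Mbar(Y)]^{\vir}}\prod_b\ev_{i_b}^*c_1(L_{H_b})=\frac1{|\fS|}\sum_{h\in\fT_\Delta(\cY,\A)}\Mult(h).
\]
\end{cor}

Example \ref{QuinticEx} is the absolute case with $X=\PP^4$, $k=5d$ and $|\fS|=(d!)^5$.

\subsection{An example with excess dimension}
Let $F=\max(0,x_1,x_2,x_3)$, and take $\Delta(\infty)=(2,2,0)$ and $\Delta(0)=\Delta(1)=(-1,-1,0)$. Then $k=2$, and $\fT_\Delta=\RR^3$ records the position $\eta$ of the single vertex. The expected dimension is zero. However, the curve lies in the tropical plane $V(F)$ whenever $\eta=(\theta,\theta,0)$, so there is a line of solutions. They are double covers of $\RR(1,1,0)$.

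Put $A=\max(\eta_1,\eta_2)$ and $B=\max(0,\eta_3)$. Then $\Phi=\max(A+d_0+d_1,B)$, and \eqref{rho} gives
\[
\rho_0=B,\qquad\rho_1=\min\Big(B,\frac{A+B}2\Big),\qquad\rho_2=A.
\]
The product $\rho_0\rho_2\cdot\fT_\Delta$ is the line of solutions with weight one. On this line $\rho_1=\min(0,\theta/2)$. The virtual class is therefore the single curve $\eta=0$, with multiplicity $-\frac12$. Dividing by the two labellings of the legs gives $-\frac14$. This is the value at $\ell=2$ of the multiple cover contribution $(-1)^{\ell-1}/\ell^2$ of \cite{GPS}.

\section{Chern roots from Chebyshev constants}\label{ProofSection}

We shall extend $E$ over a degeneration of the moduli space, in such a way that the factors of \eqref{vir} become its Chern roots. Replacing $t$ by a root only rescales the tropical picture. We may therefore assume that all lifts are defined over $K_0=\CC(\!(t)\!)$. Put $R=\CC[\![t]\!]$.

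\subsection{A norm on polynomials}
Let $\FF\supset K_0$ be a field with a non-archimedean absolute value, possibly trivial. Suppose there is $\lambda\ge0$ with $\log|q|=-\lambda\val(q)$ for all $q\in K_0^\times$. We call a point of $U(\FF)$ a \textbf{valued point}. It has a tropicalization $(h,\lambda)\in\fT_\Delta\times\RR_{\ge0}$. We extend $\Phi$, the $\rho_j$ and the $H_b$ homogeneously to all $\lambda\geq 0$ by replacing each $c_m$ with $\lambda c_m$.

At a valued point, $x=(i,s)\in\Gamma$ defines the Gauss norm $g\mapsto|g|(x)$ on $\FF[w]$ for the disc with centre $a_i$ and radius $e^s$. Thus $\log|w-a_j|(x)=d_j(x)$. For one tropical polynomial $F$ with lift $Q$, equation \eqref{Phi} becomes
\begin{align}\label{PhiAlg}
\Phi=\max_{m\in P}\log|q_mg_m|.
\end{align}
For $g\in\FF[w]$ of degree at most $k$, put
\[
\|g\|=\max_{\Gamma}\,(\log|g|-\Phi).
\]
This is the logarithm of a non-archimedean norm, and we simply call it the norm. A basis $(p_n)$ is \textbf{orthogonal} if $\|\sum\alpha_np_n\|=\max\|\alpha_np_n\|$ for all $\alpha_n\in\FF$. It is \textbf{orthonormal} if in addition all $\|p_n\|=0$. Exterior powers carry the induced norms.

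\begin{lem}\label{Cheb}
The least norm of a monic polynomial of degree $j\le k$ is $-\rho_j(h,\lambda)$. It is attained by $p_j=\prod_n(w-a_{i_n})$ for any tuple which attains the maximum in \eqref{rho}. The basis $p_0,\ldots,p_k$ is orthogonal.
\end{lem}

\begin{proof}
By definition, $-\rho_j$ is the least norm of a monic polynomial of degree $j$ with all its roots among the $a_i$. Let $b$ be a root of an arbitrary monic polynomial, in a valued extension of $\FF$. Choose $i\in J$ with $|b-a_i|$ minimal. For every $l\in J$ we have $|a_l-a_i|\le|a_l-b|$, and so
\[
|w-a_i|(l,s)=\max(e^s,|a_l-a_i|)\le\max(e^s,|a_l-b|)=|w-b|(l,s).
\]
Replacing $b$ by $a_i$ therefore does not increase the norm. This proves the first two claims.

For the last, let $\mu=\max_j\|\alpha_jp_j\|$, and let $n$ be the largest index which attains $\mu$. The sum over $j\le n$ is $\alpha_n$ times a monic polynomial of degree $n$, so its norm is at least $\mu$. The remaining terms have norm less than $\mu$. Hence the whole sum has norm $\mu$.
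\end{proof}

The section defined by $Q$ is the polynomial $g_Q=\sum_mq_mg_m$. By \eqref{PhiAlg},
\begin{align}\label{SectionNorm}
\|g_Q\|\le0,\quad\text{with equality if }\lambda=1\text{ and }h(\Gamma)\not\subset V(F).
\end{align}
Indeed, if only one monomial is active at $h(x)$, then $\log|g_Q|(x)=\Phi(x)$.

\begin{lem}\label{UnitBall}
Consider a valued point with $\lambda=0$ whose valuation ring $\cO$ is discrete. Suppose that the map extends to a prestable map $f\colon C\to X$ over $\cO$. Then $H^0(C,f^*L_F)=\{g:\|g\|\le0\}$.
\end{lem}

\begin{proof}
Here $\Phi=\max\log|g_m|$, and the $g_m$ generate $f^*L_F$. Each $x\in\Gamma$ is a valuation on the function field of $C$, and it has a centre because $C$ is proper. If $g$ extends over $C$, then some $g/g_m$ is regular at this centre. So $\log|g|(x)\le\Phi(x)$.

Conversely, suppose $\|g\|\le0$. As one moves away from $\Gamma$ in the Berkovich line, the $|g_m|$ remain constant and $|g|$ does not increase. So $|g|\le\max|g_m|$ holds everywhere, and in particular at the valuations given by the components of the special fibre. Since $C$ is normal, $g$ extends.
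\end{proof}

\subsection{A degeneration of the moduli space}\label{ModelSection}
View $t$ as a coordinate on $\Gm$, with tropical coordinate $\lambda=-\log|t|$. Choose a unimodular fan $\Sigma$ with support $\fT_\Delta\times\RR_{\ge0}$. Call a cone $\sigma$ \textbf{vertical} if $\lambda$ does not vanish identically on it, and then put $\sigma_1=\sigma\cap\{\lambda=1\}$. We take $\Sigma$ fine enough that:
\begin{itemize}
\item on each cone, every factor of \eqref{vir} is linear, and the maximum defining each $\rho_{a,j}$ is attained by one fixed tuple;
\item $\fT_\Delta(\cY,\A)$ is a union of cells $\sigma_1$.
\end{itemize}

The variety $U\times\Gm$ is the product of a torus and the complement of a hyperplane arrangement. Its closure in the toric variety of $\Sigma$ is therefore smooth, transverse to the orbits, and proper over the $t$-line \cite{Tev,LQ}. Let $\cU$ be the base change of this closure to $R$. The strata of the special fibre $\cU_0$ correspond to the vertical cones, and we write $\cU_\sigma$ for the closed stratum of $\sigma$.

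A function $\rho$ which is linear on the cones gives a $\QQ$-divisor $D_\rho=\sum_u\rho(u)D_u$. Tropical divisors compute intersection numbers with strata \cite{FS,Katz}. Precisely, if $\sigma$ is a vertical cone of codimension $n$, then the weight of $\sigma_1$ in $\psi_1\cdots\psi_n\cdot\fT_\Delta$ is
\begin{align}\label{Weights}
\lambda_\sigma\int_{\cU_\sigma}D_{\psi_1}\cdots D_{\psi_n}.
\end{align}
Here the integral is the weight of the cone $\sigma$. The factor $\lambda_\sigma$ is the least positive value of $\lambda$ on the lattice spanned by $\sigma$, and it comes from slicing with $\lambda=1$. If $\sigma$ is a ray, then $\lambda_\sigma$ is also the multiplicity of $\cU_\sigma$ in $\cU_0$.

The factors of \eqref{vir} may have fractional slopes, and $\cU$ need not map to $\Mbar$. We remedy both at once. Choose a normal integral scheme $\Ut$ and a proper, surjective, generically finite map $\pi\colon\Ut\to\cU$ such that:
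\begin{itemize}
\item the function field of $\Ut$ contains $\nu$-th roots of the coordinates of $\TT\times\Gm$, where $\nu$ is a common denominator of all slopes;
\item the map $U\to\Mbar$ induces a morphism $\kappa\colon\Ut_{K_0}\to\Mbar_{K_0}$.
\end{itemize}
Such a scheme is obtained by normalizing a component of the closure of a graph, after covering $\Mbar$ by a proper scheme. The degree of $\kappa$ is $|\fS|\deg\pi$. We write $\Ut(\sigma)$ for the preimage of the affine toric chart of $\sigma$. For a linear function $\ell$ with denominator $\nu$, we write $\chi^\ell$ for the monomial with $\log|\chi^\ell|=\ell$.

We use two kinds of valued points of $\Ut$.
\begin{enumerate}
\item[(V1)] A prime divisor of $\Ut(\sigma)$ gives a valued point over the function field, with $(h,\lambda)\in\sigma$. Since $\Ut$ is normal, a rational function is regular on $\Ut(\sigma)$ if it has absolute value at most one at all these points.
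\item[(V2)] A point of the special fibre lying over the open stratum of $\sigma$ is the specialization of a discretely valued point of $\pi^{-1}(U)$. For such a point, $(h,\lambda)$ lies in the relative interior of $\sigma$.
\end{enumerate}

\begin{prop}\label{Bundle}
There is a vector bundle $\cE$ on $\Ut$, with a section $\xi$, such that:
\begin{enumerate}
\item $\cE$ has a filtration by subbundles whose quotients are line bundles with first Chern classes $\pi^*D_\psi$, where $\psi$ runs through the factors of \eqref{vir};
\item on the generic fibre, $(\cE,\xi)$ is the pullback under $\kappa$ of $E$ and its section;
\item $\xi$ has no zeros over the open stratum of a vertical cone $\sigma$ unless $\sigma_1\subset\fT_\Delta(\cY,\A)$.
\end{enumerate}
\end{prop}

\begin{proof}
We construct one summand $\cV$ for each $F=F_a$. For a cone $\sigma$, let $p_j^\sigma$ be the polynomial of Lemma \ref{Cheb} for a tuple which is optimal on $\sigma$. Let $\rho_j^\sigma$ be a linear function which agrees with $\rho_j$ on $\sigma$. Consider the polynomials
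\[
\chi^{\rho_j^\sigma}p_j^\sigma,\qquad 0\le j\le k.
\]
By Lemma \ref{Cheb}, they form an orthonormal basis at every valued point which tropicalizes into $\sigma$. The transition matrix between two orthonormal bases has entries of absolute value at most one. So by (V1), the transition matrix for $\sigma$ and $\sigma'$ is regular on $\Ut(\sigma)\cap\Ut(\sigma')=\Ut(\sigma\cap\sigma')$, and so is its inverse. These bases therefore define a vector bundle $\cV$.

The transition matrices are triangular, since $p_j^\sigma$ is monic of degree $j$. So $\cV$ is filtered by degree, and its $j$-th quotient is generated on $\Ut(\sigma)$ by $\chi^{\rho_j^\sigma}w^j$. This line bundle has first Chern class $\pi^*D_{\rho_j}$.

By \eqref{SectionNorm} and (V1), $g_Q$ is a regular section of $\cV$. Consider a point of the special fibre and a valued point as in (V2), rescaled so that $\lambda=1$. If $h(\Gamma)\not\subset V(F)$, then $\|g_Q\|=0$. So some coordinate of $g_Q$ is a unit, and the section does not vanish at the given point.

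The prime divisors of the generic fibre have $\lambda=0$. By Lemma \ref{UnitBall}, the bundles $\cV$ and $\kappa^*V_a$ determine the same lattice of polynomials at each of them. By normality they coincide on the generic fibre.

For an incidence condition $(i,H)$, we use instead the one-dimensional space $\FF$ with norm $\|g\|=\log|g|-H(h(E_i))$. The section is the value of the lift of $H$ at $f(a_i)$, and the same arguments apply. Let $\cE$ be the direct sum of all these bundles. If $\sigma_1\not\subset\fT_\Delta(\cY,\A)$, then every $h$ in the relative interior of $\sigma_1$ violates one of the conditions. The corresponding component of $\xi$ is then nonzero, which proves (3).
\end{proof}

\subsection{Changing the flag}
Any other flag with piecewise linear norms gives the same cycle. This holds locally on $\fT_\Delta$.

\begin{lem}\label{Flags}
Let $\mathcal N\subset\fT_\Delta$ be open, and let $F$ be one of the $F_a$. Let $p_0,\ldots,p_k$ be polynomials in $w$ of degree at most $k$, with coefficients regular on $U$. Suppose there are rational piecewise linear functions $\rho'_0,\ldots,\rho'_k$ on $\mathcal N$ with
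\[
\|p_0\wedge\cdots\wedge p_n\|=-\rho'_0(h)-\cdots-\rho'_n(h)
\]
for all $n$, at every valued point with $\lambda=1$ and $h\in\mathcal N$. Then over $\mathcal N$ one may replace $\rho_0\cdots\rho_k$ by $\rho'_0\cdots\rho'_k$ in \eqref{vir}. This may be done for several $F_a$ at once.
\end{lem}

\begin{proof}
It suffices to compare the two cycles near a rational point $h\in\mathcal N$. Refine $\Sigma$ so that the cells containing $h$ are bounded subsets of $\mathcal N$ on which the $\rho'_j$ are affine, and enlarge $\nu$ accordingly. Let $\tau_1$ be such a cell. On $\Ut(\tau)$ consider
\[
\chi^{\rho'_0+\cdots+\rho'_n}\,p_0\wedge\cdots\wedge p_n.
\]
Since $\tau_1$ is bounded, a prime divisor of $\Ut(\tau)$ either has its generic point over $U$ or has $\lambda>0$. So by (V1) this is a regular section of $\Lambda^{n+1}\cV$, and by (V2) it has no zeros on the special fibre. Near the special fibre these sections define a complete flag of subbundles of $\cV$, compatibly for different $\tau$. The quotients have first Chern classes $\pi^*D_{\rho'_j}$.

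If $h\in\sigma_1$, then the charts $\Ut(\tau)$ with $\tau\supset\sigma$ cover $\pi^{-1}(\cU_\sigma)$. Both $\prod\pi^*D_{\rho_j}$ and $\prod\pi^*D_{\rho'_j}$ are thus equal to the top Chern class of $\cV$ there. The claim follows from \eqref{Weights} and the projection formula.
\end{proof}

\subsection{Proof of Theorem \ref{MainThm}}

\subsubsection{Support and independence of choices}
Suppose $\sigma_1\not\subset\fT_\Delta(\cY,\A)$. The same is then true for every cone containing $\sigma$. By Proposition \ref{Bundle}(3), the section $\xi$ has no zeros on $\pi^{-1}(\cU_\sigma)$, so the top Chern class of $\cE$ vanishes there. By Proposition \ref{Bundle}(1) and \eqref{Weights}, the weight of $\sigma_1$ is zero.

Another choice of $\infty,0,1$ gives another coordinate $w'$ on the source curve. It changes $\TT$ by a monomial isomorphism, up to signs. It does not change the normed space $H^0(\PP^1,f^*L_F)$, because the norm depends only on the ratios $g/q_mg_m$ along $\Gamma$. The sections represented by the powers of $w'$ are regular over $U$. By Lemma \ref{Cheb} they satisfy the hypothesis of Lemma \ref{Flags}, with $\rho'_j$ the Chern roots for the new choice. This proves (1).

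\subsubsection{Specialization}
Now assume that the dimension is zero, and let $\cZ\subset\Ut$ be the zero scheme of $\xi$. For a connected component $\cC$ of $\fT_\Delta(\cY,\A)$, let $\Ut(\cC)$ be the union of the charts $\Ut(\sigma)$ with $\sigma$ vertical and $\sigma_1\subset\cC$. The special fibres of these open sets are disjoint, and they cover the special fibre of $\cZ$ by Proposition \ref{Bundle}(3). Since $\cZ$ is proper over the complete local ring $R$, it decomposes accordingly into open and closed pieces $\cZ_\cC$.

Let $n_\cC$ be the degree of the part of the localized top Chern class of $(\cE,\xi)$ on $\Ut_{K_0}$ which lies on $\cZ_\cC$. We claim that
\begin{align}\label{nC}
n_\cC=\deg\pi\cdot\sum_{h\in\cC}\Mult(h).
\end{align}
Localized Chern classes and degrees are compatible with specialization \cite[\S20.3]{Ful}. So we may compute $n_\cC$ on the cycle $[\Ut_0]=\sum n_W[W]$ of the special fibre.

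Let $W$ be a component, and let $\sigma$ be the cone whose open stratum contains the generic point of $\pi(W)$. The zeros of $\xi$ on $W$ lie over strata of cones $\tau\supset\sigma$ with $\tau_1\subset\fT_\Delta(\cY,\A)$. If there are any, they all belong to the component which contains $\sigma_1$. So $W$ contributes $n_W\int_Wc_{\mathrm{top}}(\cE)$ to that component and nothing to the others. By Proposition \ref{Bundle}(1), this number is the degree of $\prod_\psi D_\psi$ on $n_W\pi_*[W]$. Finally,
\[
\pi_*[\Ut_0]=\deg\pi\cdot\sum_{\sigma}\lambda_\sigma[\cU_\sigma],
\]
where the sum runs over the vertical rays. Together with \eqref{Weights}, this proves \eqref{nC}.

A point of $\pi^{-1}(U)$ with tropicalization $(h,1)$ specializes to a point over the stratum of the cone whose relative interior contains $(h,1)$. In particular, if it lies in $\cZ$, then it lies in $\cZ_\cC$ exactly when $h\in\cC$.

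\subsubsection{Descent to the space of stable maps}
We claim that the generic fibres of $\cZ_\cC$ and $\cZ_{\cC'}$ have disjoint images under $\kappa$, unless $\cC$ and $\cC'$ lie in the same $\fS$-orbit. To see this, replace $\Mbar$ by its coarse space and pass to Berkovich spaces over $K_0$.

Let $\Theta_\cC\subset\Ut_{K_0}^{\mathrm{an}}$ be the set of points which specialize into $\cZ_\cC$. These sets are open, and together they contain $\kappa^{-1}(Z)$. Let $u$ be a closed point of $Z$. Since $\kappa$ is proper, $u$ has a connected open neighbourhood $B$ with $\kappa^{-1}(B)\subset\bigcup\Theta_\cC$. The set $B^\circ=B\cap(U/\fS)^{\mathrm{an}}$ is the complement of a nowhere dense closed analytic subset of a connected normal space. It is therefore connected \cite[\S3.3]{Ber}.

A point of $\Theta_\cC$ lying over $U$ tropicalizes into $\cC$. So tropicalization maps $B^\circ$ continuously to $\fT_\Delta(\cY,\A)/\fS$, and the image lies in a single connected component. If $\cZ_\cC$ meets $\kappa^{-1}(u)$, then $\Theta_\cC\cap\kappa^{-1}(B)$ is open and nonempty, so it contains a point over $U$. That single component is therefore the image of $\cC$. This proves the claim.

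Let $Z_{\fS\cC}$ be the union of the images of the $\cZ_{\cC'}$ for $\cC'$ in the orbit of $\cC$. These sets are closed and disjoint, and they cover $Z$ because $\kappa$ is surjective. By Proposition \ref{Bundle}(2) and the compatibility of localized Chern classes with proper pushforward,
\[
|\fS|\deg\pi\cdot\deg[Z_{\fS\cC}]^{\vir}=\sum_{\cC'\subset\fS\cC}n_{\cC'}.
\]
With \eqref{nC}, this proves (2).

\subsubsection{Bounded components}
The scheme $\cZ_\cC$ is proper over $R$ and its special fibre lies in the open set $\Ut(\cC)$. So all of it lies in $\Ut(\cC)$. If $\cC$ is bounded, the generic fibre of $\Ut(\cC)$ is $\pi^{-1}(U_{K_0})$. The image under $\pi$ of the generic fibre of $\cZ_\cC$ is then a complete subvariety of the affine variety $U_{K_0}$, so it is finite. It consists of the zeros in $U$ which tropicalize into $\cC$. Since $U$ is smooth, an isolated zero contributes its length to the localized top Chern class. So $n_\cC$ is $\deg\pi$ times the total length, and \eqref{nC} proves (3).\qed

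\section{Multiplicities from local data}

The function $\rho_j$ involves the whole curve. We now replace the Chern roots by functions which each involve only a small part of it.

\subsection{A local formula}
Fix one of the polynomials $F$ and a rational point $h_0\in\fT_\Delta$. For $x\in\Gamma$, let $\delta_x$ be the sum of the outgoing slopes of $F\circ h_0$ at $x$. This is also the sum of the outgoing slopes of $\Phi$. It is a nonnegative integer, and $\sum_x\delta_x=k$. We call $x$ a \textbf{bend} if $\delta_x>0$. At a point $x$ which is neither a bend nor a vertex, let $k_x$ be the upward slope of $\Phi$. Every monomial $m$ active at $h_0(x)$ then satisfies $\sum_{i\text{ below }x}e_{im}=k_x$.

Choose a rational $\gamma>0$ such that distinct bends and vertices are more than $3\gamma$ apart. For a bend $v$ of height $s_v$, put
\[
\Gamma_v=\{(i,s): i\text{ lies below }v,\ |s-s_v|\le\gamma\}.
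\]
For $h_0$ this is the ball of radius $\gamma$ about $v$, and the same formula defines a subtree for all nearby $h$. Choose a leg $i_x$ below each lower endpoint $x$ of $\Gamma_v$. For $0\le j<\delta_v$, define
\begin{align}\label{LocalRho}
\Phi_v=\Phi-\sum_xk_xd_{i_x},\qquad
\rho_{v,j}(h)=\max_{i_1,\ldots,i_j\text{ below }v}\ \min_{\Gamma_v}\ (\Phi_v-d_{i_1}-\cdots-d_{i_j}).
\end{align}
Near $h_0$, and up to an affine function, $\rho_{v,j}$ depends only on $h|_{\Gamma_v}$ and on the monomials active at $h_0(v)$. We also keep the last Chern root. It depends only on the end of the root leg, since
\[
\rho_k=\max\{c_m+\langle m,\eta\rangle: e_{\infty m}=0\}.
\]
Indeed, points far out on $E_\infty$ give the inequality $\le$ in \eqref{rho}, and the roots of a maximizing $g_m$ give a tuple with equality.

\begin{thm}\label{LocalThm}
In a neighbourhood of $h_0$, the factor $\rho_0\cdots\rho_k$ of the tropical virtual class may be replaced by
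\[
\rho_k\cdot\prod_{\text{bends }v}\ \prod_{j=0}^{\delta_v-1}\rho_{v,j}.
\]
This may be done for all the $F_a$ at once.
\end{thm}

\begin{proof}
Add a formal bend $\infty$ above all the others, with $\delta_\infty=1$. Let $\Gamma_\infty$ be a single point far out on $E_\infty$, regarded as its own lower endpoint. Then $\rho_{\infty,0}=\rho_k$.

For $x$ neither a bend nor a vertex, and $m$ active at $h_0(x)$, put
\[
G_{x,m}=\prod_{i\text{ below }x}(w-a_i)^{e_{im}}.
\]
This is monic of degree $k_x$. On the subtree below $x$, the function $\log|G_{x,m}|$ differs from $\log|q_mg_m|$ by a constant. So by \eqref{PhiAlg}:
\begin{equation}\label{Branch}
\text{if $m$ is active at $h(x)$, then $\log|G_{x,m}|-\Phi$ is maximal on this subtree at $x$.}
\end{equation}

Removing the path from a bend $v$ to the root leaves finitely many branches. On each branch take the point $x$ at distance $\gamma$ from the path, and a monomial $m_x$ active at $h_0(x)$. Put $G_v=\prod_xG_{x,m_x}$. For $v=\infty$, use the single point $x\in\Gamma_\infty$. Order the bends so that each comes after those below it. We shall apply Lemma \ref{Flags} to the $k+1$ polynomials $w^jG_v$ with $0\le j<\delta_v$, ordered by $v$ and then by $j$.

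Fix a valued point with $\lambda=1$ and $h$ near $h_0$. We write $\varepsilon$ for any quantity which tends to zero as $h\to h_0$, uniformly in all other data. Define $G'_v$ in the same way as $G_v$, except that at the lower endpoints $x$ of $\Gamma_v$ we use monomials which are active at $h(x)$. These are also active at $h_0(x)$. On $\Gamma_v$ we have
\[
\log|G_v|=\log|G'_v|=\sum_xk_xd_{i_x}+\ell_v(h),
\]
where the sum is over the lower endpoints and $\ell_v$ is a linear combination of the $d_{ij}$. For a polynomial $p$ of degree less than $\delta_v$, put $\|p\|_v=\max_{\Gamma_v}(\log|pG_v|-\Phi)$. We claim:
\begin{enumerate}
\item[(a)] $\|pG'_v\|=\|p\|_v$ and $\|pG_v\|\le\|p\|_v+\varepsilon$.
\item[(b)] If $v'$ is neither equal to $v$ nor below it, then $\log|pG_v|-\Phi$ and $\log|pG'_v|-\Phi$ are at most $\|p\|_v-\gamma+\varepsilon$ on $\Gamma_{v'}$.
\item[(c)] On $\Gamma_v$ we have $\log|p(G_v-G'_v)|-\Phi\le\|p\|_v-\gamma$.
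\end{enumerate}
For $h=h_0$, the function $\log|G_v|-\Phi$ has slope at most $-\delta_v$ along the path above $v$. On each branch it is bounded by its value at the attaching point, by \eqref{Branch}. For nearby $h$ it changes by at most $\varepsilon$ as a function on $J\times\RR$, and its slope remains $-\delta_v$ on the segment of length $\gamma$ above $\Gamma_v$. The same holds for $G'_v$. On the other hand, $\log|p|$ has upward slope between $0$ and $\delta_v-1$ everywhere. This gives (b). It also gives (a), where below $\Gamma_v$ we apply \eqref{Branch} for $h$ itself in the case of $G'_v$. For (c), note that on $\Gamma_v$ each ratio $(w-a_i)/(w-a_{i_x})$ with $i$ below $x$ differs from $1$ by at most $e^{-\gamma}$.

Now consider a nonzero sum $\sum_vp_vG'_v$ with $\deg p_v<\delta_v$. Let $\mu=\max\|p_v\|_v$, and let $v$ be the last bend which attains $\mu$. By (a) and (b), all the other terms are smaller than $\mu$ on $\Gamma_v$. So the sum has norm $\mu$, attained on $\Gamma_v$. The spaces of polynomials $pG'_v$ therefore give an orthogonal decomposition of the space of polynomials of degree at most $k$.

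The proof of Lemma \ref{Cheb} applies to $\|\cdot\|_v$, using only the legs below $v$. It gives an orthogonal basis of monic polynomials $p_{v,j}$ of degree $j$, with $\|p_{v,j}\|_v=\ell_v-\rho_{v,j}$. After extending $\FF$, rescale the $p_{v,j}G'_v$ to an orthonormal basis $b'_0,\ldots,b'_k$. Rescale the $p_{v,j}G_v$ by the same factors to obtain $b_0,\ldots,b_k$.

Suppose $b_n$ belongs to the bend $v$, and expand $b_n-b'_n$ in the basis $b'$. By (a), its norm is at most $\varepsilon$. Split it into the part belonging to the bends strictly below $v$ and the remaining part. The norm of the remaining part is attained on some $\Gamma_{v'}$ with $v'$ not strictly below $v$. On that set, both $b_n-b'_n$ and the first part are at most $-\gamma+\varepsilon$, by (b) and (c). So the remaining part has norm at most $-\gamma+\varepsilon$.

The matrix expressing $b$ in terms of $b'$ is thus a unitriangular matrix with entries of absolute value at most $e^{\varepsilon}$, plus a matrix with entries of absolute value at most $e^{-\gamma+\varepsilon}$. Once $(k+1)\varepsilon<\gamma$, the second matrix changes every minor by an element of absolute value less than one. Hence $\|b_0\wedge\cdots\wedge b_n\|=0$ for all $n$. This is the hypothesis of Lemma \ref{Flags} for the polynomials $w^jG_v$ and the functions $\rho_{v,j}-\ell_v$. The linear terms $\ell_v$ do not affect divisors.
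\end{proof}

\subsection{The transverse case}
We say that $h_0$ is \textbf{simple} for $F$ if every bend has $\delta_v=1$, and exactly two monomials are active at $h_0(x)$ whenever $x$ is not a bend.

At a bend with $\delta_v=1$, balancing shows that each active monomial becomes inactive along exactly one of the directions leaving $v$. If $n$ monomials are active and there are $e$ directions, then simplicity gives $e(n-2)=n$. So a bend is either a trivalent vertex with three active monomials or an interior point of an edge with four.

Suppose also that $\Gamma$ is trivalent. Near $h_0$ the fan $\fT_\Delta$ is then a vector space, with integral coordinates given by the position of one vertex and the lengths of the bounded edges. Along each connected component $C$ of the complement of the bends, the same two monomials $m,m'$ are active. The vector $m_C=m-m'$ annihilates the directions of the edges of $C$. So
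\[
\ell_C(h)=c_m-c_{m'}+\langle m_C,h(x)\rangle,\qquad x\in C,
\]
is a well-defined affine function near $h_0$. It vanishes when $C$ stays in its facet of $V(F)$. Let $S$ consist of the component containing the end of $E_\infty$, together with one component directly below each bend. Then $\#S=k+1$.

\begin{cor}\label{SimpleCor}
Suppose that the expected dimension is zero, that $\Gamma$ is trivalent, and that $h_0$ is simple for every $F_a$. Take $\A$ empty, and let $S_a$ be the set $S$ for $F_a$. Then
\[
\Mult(h_0)=\big|\det(d\ell_C)_{a,\ C\in S_a}\big|.
\]
\end{cor}

\begin{proof}
For each $a$, apply the factors of Theorem \ref{LocalThm} in order from the root downwards. We show that, up to affine functions, they act as the functions $\max(0,\ell_C)$ with $C\in S_a$. We show at the same time that the resulting cycle lies in $\{\ell_C=0\}$ for every component $C$ reached so far. For $\rho_k$ both claims are clear.

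At a bend $v$, the function $\Phi_v$ is nondecreasing upwards on $\Gamma_v$. So $\rho_{v,0}$ is the least of its values at the lower endpoints. If $v$ is interior to an edge and $C$ is the component below it, this value is $\max(0,\ell_C)$ plus an affine function.

If $v$ is trivalent, let $y_1,y_2,y_3$ be the values of the three active monomials at $h(v)$, where the first two are those active above $v$. Up to an affine function,
\[
\rho_{v,0}=\min\big(\max(y_1,y_3),\max(y_2,y_3)\big).
\]
By induction $y_1=y_2$ on the cycle obtained so far. There $\rho_{v,0}$ equals $\max(0,\ell_C)$ up to an affine function, for either component $C$ below $v$. Its divisor lies in $\{y_1=y_2=y_3\}$, which completes the induction.

The product of the functions $\max(0,\ell_C)$ on a vector space has weight $|\det(d\ell_C)|$ at $h_0$.
\end{proof}

\begin{rmk}
When this determinant is nonzero, the brackets of \cite[Thm.~5.1]{MR} compute it. Choose a vertex as a sink, and place $z^{\Delta(i)}\in\mathbb{Z}[N]\otimes\Lambda^*M$ on each leg $E_i$. At every other vertex, combine the incoming elements by
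\[
(z^n\alpha,\ z^{n'}\alpha')\longmapsto z^{n+n'}\iota_{n+n'}(\alpha\wedge\alpha').
\]
On one non-contracted edge of each $C\in S_a$, multiply by $m_C$. The product at the sink lies in $\Lambda^rM$, and its index is $\Mult(h_0)$.

To reduce this to the setting of \cite{MR}, attach a contracted leg to each chosen edge. Impose on it the condition $m_C\wedge m''$, where $m''$ takes the value one on the primitive direction of the edge. This multiplies both the determinant and the bracket by the weight of the edge.
\end{rmk}

\begin{thebibliography}{ACGS}

\bibitem[ACGS]{ACGS} D.~Abramovich, Q.~Chen, M.~Gross, B.~Siebert, \emph{Decomposition of degenerate Gromov-Witten invariants}, Compos. Math. 156 (2020).

\bibitem[AR]{AR} L.~Allermann, J.~Rau, \emph{First steps in tropical intersection theory}, Math. Z. 264 (2010).

\bibitem[Ber]{Ber} V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.

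\bibitem[Bha]{Bh} M.~Bhargava, \emph{$P$-orderings and polynomial functions on arbitrary subsets of Dedekind rings}, J. Reine Angew. Math. 490 (1997).

\bibitem[Ful]{Ful} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[FP]{FP} W.~Fulton, R.~Pandharipande, \emph{Notes on stable maps and quantum cohomology}, in Algebraic geometry, Santa Cruz 1995, Amer. Math. Soc., 1997.

\bibitem[FS]{FS} W.~Fulton, B.~Sturmfels, \emph{Intersection theory on toric varieties}, Topology 36 (1997).

\bibitem[Gat]{Gat} A.~Gathmann, \emph{Absolute and relative Gromov-Witten invariants of very ample hypersurfaces}, Duke Math. J. 115 (2002).

\bibitem[GKM]{GKM} A.~Gathmann, M.~Kerber, H.~Markwig, \emph{Tropical fans and the moduli spaces of tropical curves}, Compos. Math. 145 (2009).

\bibitem[GMO]{GMO} A.~Gathmann, H.~Markwig, D.~Ochse, \emph{Tropical moduli spaces of stable maps to a curve}, arXiv:1705.08308.

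\bibitem[GO]{GO} A.~Gathmann, D.~Ochse, \emph{Moduli spaces of curves in tropical varieties}, arXiv:1705.07626.

\bibitem[GM]{GM} A.~Gibney, D.~Maclagan, \emph{Equations for Chow and Hilbert quotients}, Algebra Number Theory 4 (2010).

\bibitem[Gro]{AGr} A.~Gross, \emph{Intersection theory on tropicalizations of toroidal embeddings}, Proc. Lond. Math. Soc. 116 (2018).

\bibitem[GPS]{GPS} M.~Gross, R.~Pandharipande, B.~Siebert, \emph{The tropical vertex}, Duke Math. J. 153 (2010).

\bibitem[Kat]{Katz} E.~Katz, \emph{Tropical intersection theory from toric varieties}, Collect. Math. 63 (2012).

\bibitem[KM]{KM} K.~Kaveh, C.~Manon, \emph{Toric vector bundles, valuations and tropical geometry}, preprint.

\bibitem[KKP]{KKP} B.~Kim, A.~Kresch, T.~Pantev, \emph{Functoriality in intersection theory and a conjecture of Cox, Katz, and Lee}, J. Pure Appl. Algebra 179 (2003).

\bibitem[KP]{KP} B.~Kim, R.~Pandharipande, \emph{The connectedness of the moduli space of maps to homogeneous spaces}, in Symplectic geometry and mirror symmetry, World Scientific, 2001.

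\bibitem[Kon]{Kon} M.~Kontsevich, \emph{Enumeration of rational curves via torus actions}, in The moduli space of curves, Birkh\"auser, 1995.

\bibitem[LQ]{LQ} M.~Luxton, Z.~Qu, \emph{Some results on tropical compactifications}, Trans. Amer. Math. Soc. 363 (2011).

\bibitem[MakR]{MakR} C.~Y.~Mak, H.~Ruddat, \emph{Tropically constructed Lagrangians in mirror quintic threefolds}, arXiv:1904.11780.

\bibitem[MR1]{MRud} T.~Mandel, H.~Ruddat, \emph{Descendant log Gromov-Witten invariants for toric varieties and tropical curves}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem[MR2]{MR} T.~Mandel, H.~Ruddat, \emph{Tropical quantum field theory, mirror polyvector fields, and multiplicities of tropical curves}, arXiv:1902.07183.

\bibitem[Man]{Man} C.~Manolache, \emph{Virtual pull-backs}, J. Algebraic Geom. 21 (2012).

\bibitem[Mik]{Mi} G.~Mikhalkin, \emph{Enumerative tropical algebraic geometry in $\RR^2$}, J. Amer. Math. Soc. 18 (2005).

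\bibitem[NS]{NS} T.~Nishinou, B.~Siebert, \emph{Toric degenerations of toric varieties and tropical curves}, Duke Math. J. 135 (2006).

\bibitem[OR]{OR} B.~Osserman, J.~Rabinoff, \emph{Lifting non-proper tropical intersections}, arXiv:1109.5733.

\bibitem[Pay]{Pay} S.~Payne, \emph{Moduli of toric vector bundles}, Compos. Math. 144 (2008).

\bibitem[Ran]{Ran} D.~Ranganathan, \emph{Skeletons of stable maps I: rational curves in toric varieties}, J. Lond. Math. Soc. 95 (2017).

\bibitem[RU]{RU} D.~Ranganathan, J.~Usatine, \emph{Gromov-Witten theory and invariants of matroids}, Selecta Math. 28 (2022).

\bibitem[Tev]{Tev} J.~Tevelev, \emph{Compactifications of subvarieties of tori}, Amer. J. Math. 129 (2007).

\bibitem[Vig]{Vig} M.~D.~Vigeland, \emph{Smooth tropical surfaces with infinitely many tropical lines}, Ark. Mat. 48 (2010).

\bibitem[Yam]{Yam} Y.~Yamamoto, \emph{Tropical contractions to integral affine manifolds with singularities}, arXiv:2105.10141.

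\end{thebibliography}

\end{document}
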